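\documentclass[12pt]{amsart}
\usepackage{amsfonts,latexsym,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
{\theoremstyle{definition} \newtheorem{defin}[theorem]{Definition}}
{\theoremstyle{remark} \newtheorem{example}[theorem]{Example}}
\numberwithin{equation}{section}

\newcommand{\Abb}{{\mathbb{A}}}
\newcommand{\Cbb}{{\mathbb{C}}}
\newcommand{\Pbb}{{\mathbb{P}}}
\newcommand{\Rbb}{{\mathbb{R}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\DR}{DR}
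\newcommand{\bCh}{\overline{\Ch}}

\title{A Hodge index theorem for characteristic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The characteristic cycle of a simple $\cD$-module is in general reducible
and nonreduced. We prove that it nevertheless satisfies the Hodge index
theorem, and hence the Alexandrov-Fenchel inequalities, as an irreducible
variety does. This holds on every nonsingular complex projective variety and
for all divisor classes, and the module need not be regular, or even
holonomic. The result is a case of a theorem on arbitrary, possibly
noncommutative, one-parameter deformations of the category of coherent
sheaves on a projective scheme.

Passing from cycles to characteristic classes, we obtain a Bogomolov
inequality for simple holonomic modules with arbitrary singularities, sharp
bounds for their polar degrees, a Castelnuovo bound for the intersection
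cohomology of singular varieties, and inequalities linking the rank of a
simple module over the Weyl algebra to the rank of its Fourier transform.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Intersection numbers of divisors on an irreducible projective variety obey
the Hodge index theorem, and through it the inequalities of Khovanskii and
Teissier (\cite{Laz}, \S1.6). On a reducible cycle these inequalities fail.
Characteristic classes of singular varieties are computed by intersecting
divisors with cycles in a cotangent bundle, and those cycles are usually
reducible. Does the Hodge index theorem survive for them? We show that it
does whenever the cycle comes from a {\em simple\/} object.

The question is suggested by \cite{Alu04}. There Aluffi realizes the conormal
and characteristic cycles of a hypersurface by blow-up algebras, recovers the
Chern-Mather and Chern-Schwartz-MacPherson classes as their `shadows', and
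asks what happens beyond hypersurfaces. Formulas for arbitrary subschemes
have since been found (\cite{Alu19}, \cite{Alu26}). But a blow-up of a
variety is irreducible, so it yields inequalities as well as formulas. Huh's
proof of the log-concavity of chromatic polynomials \cite{Huh} uses exactly
this property of the blow-up of a Jacobian ideal.

In higher codimension the characteristic cycle of a subscheme need not be
effective, even up to sign. Effective cycles come from perverse sheaves and
$\cD$-modules, and every irreducible variety carries a canonical simple
perverse sheaf, its intersection complex. However, simplicity does not make
the cycle irreducible, not even for Schubert varieties in type~$A$
(\cite{KSa}). General results such as involutivity (\cite{Gab}) restrict the
components of the cycle, but not their multiplicities.

Our main result (Theorem~\ref{main}) is the following. Let $M$ be a simple
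coherent $\cD_X$-module on a nonsingular complex projective variety $X$. Let
$Z$ be the closure of its characteristic cycle in $\Pbb(T^*X\oplus\cO)$, and
assume $N=\dim Z\ge 2$. {\em Then, for all nef classes $H_1,\dots,H_{N-2}$,
the form
$$(\alpha,\beta)\mapsto \alpha\cdot\beta\cdot H_1\cdots H_{N-2}\cdot Z$$
on the N\'eron-Severi space of $\Pbb(T^*X\oplus\cO)$ has at most one positive
eigenvalue.\/} Nothing is assumed about the support of $M$, its
singularities, or its irregularity.

In the first part of the paper we isolate the reason. A degeneration of an
irreducible projective variety satisfies the Hodge index theorem for those
divisors that extend to the general fiber. We prove (Theorem~\ref{index})
that neither a commutative general fiber nor an extension of the divisors is
needed. It suffices that the cycle support the special fiber of an `integral'
object in some deformation of the category of coherent sheaves. The idea is
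that such an object has many special fibers, all with the same class in the
Grothendieck group. For each line bundle we can choose one whose twist by
that line bundle is nearly semistable, and a failure of the Hodge index
theorem would give these twists too much cohomology. In the second part we
show that a simple $\cD$-module defines an integral object
(Proposition~\ref{integral}).

In the third part we pass to shadows. We obtain a Bogomolov inequality for
simple holonomic modules (Theorem~\ref{bogomolov}). On projective space we
find that all polar degrees and Betti numbers of such a module are bounded in
terms of two numbers, its rank and its ramification along a general line
(Corollary~\ref{betti}). We also extend Zak's Castelnuovo bound for Betti
numbers \cite{Zak} to the intersection cohomology of singular varieties
(Corollary~\ref{castelnuovo}), and give an application to the Fourier
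transform (Corollary~\ref{fourier}).
\vskip 6pt

The closest earlier result known to us is Mochizuki's Bogomolov-Gieseker
inequality for stable good filtered flat bundles (\cite{Moc},
Corollary~14.5.1), which builds on work of Simpson. It is proved analytically
and concerns parabolic Chern classes on a normal crossing model;
Theorem~\ref{bogomolov} is a counterpart for characteristic cycles. The
nonnegativity of the numbers in Proposition~\ref{nef} is known, see
\cite{AMSS}. We have not found Theorems~\ref{index} and~\ref{main} in the
literature.

The ingredients of the proof are classical. Proposition~\ref{langton} adapts
Langton's elementary modifications (\cite{Lgt}; \cite{HL}, \S2.B), which were
applied to $\cO$-coherent modules over rings of differential operators by
Simpson \cite{Sim} and Langer \cite{Lan}. Lemma~\ref{gm} is a form of the
Grauert-M\"ulich argument, and Lemma~\ref{bound} counts sections in the
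manner of Le~Potier and Simpson (\cite{HL}, \S\S3.1 and~3.3). Deducing a
Hodge index theorem from Riemann-Roch goes back to Grothendieck \cite{Gro}.
We prove all of these steps in the form in which we need them.


\section{Deformations and lattices}\label{lattices}

\subsection{}
We work over $\Cbb$. In this section $P$ is a projective scheme and sheaves
are coherent. If $\dim F\le N$, then $[F]_N$ denotes the $N$-dimensional
cycle of $F$. A line bundle and its first Chern class are denoted by the same
letter. A sequence of nonnegative numbers is {\em log-concave\/} if
$a_i^2\ge a_{i-1}a_{i+1}$ for all $i$ and no zero lies between two nonzero
terms.

\begin{defin}
A {\em deformation\/} of $P$ is an abelian category $\cC$, with an
endomorphism $\hbar$ of its identity functor, and an equivalence between
$\Coh(P)$ and the full subcategory of objects killed by $\hbar$.

An object $E$ is {\em flat\/} if $\hbar:E\to E$ is injective. Its {\em
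special fiber\/} is the sheaf $\overline E=E/\hbar E$. A {\em lattice\/} in
$E$ is a subobject containing $\hbar^aE$ for some $a$.
\end{defin}

No general fiber is mentioned in this definition. We express its
irreducibility in terms of quotients that exist to all orders in $\hbar$.

\begin{defin}
A {\em formal quotient\/} of a flat object $E^0$ is a chain $E^0\supset
E^1\supset E^2\supset\cdots$ such that $\hbar E^j\subset E^{j+1}$ and
$$\hbar:\ E^j/E^{j+1}\longrightarrow E^{j+1}/E^{j+2}$$
is an isomorphism for all $j\ge0$. Its {\em fiber\/} is the sheaf $E^0/E^1$.

A flat object $E$ is {\em integral of dimension $N$\/} if $\dim\overline E=N$
and the following holds: whenever a formal quotient of a lattice
$E^0\subset E$ has a fiber of dimension $N$, we have $E^1=\hbar E^0$.
\end{defin}

\begin{example}
If $\mathcal P$ is a projective scheme over $\Cbb[[\hbar]]$ with special
fiber $P$, then $\Coh(\mathcal P)$ is a deformation of $P$. By Grothendieck's
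existence theorem, formal quotients are the same as flat quotients. So the
structure sheaf of a flat integral subscheme is integral. Coherent modules
over a deformation quantization of a projective manifold (\cite{KS}) form a
deformation that has no commutative general fiber.
\end{example}

\begin{theorem}\label{index}
Let $E$ be an integral object of dimension $N\ge2$ in a deformation of $P$,
and let $Z=[\overline E]_N$. For all nef classes $H_1,\dots,H_{N-2}$, the form
$$(\alpha,\beta)\mapsto\alpha\cdot\beta\cdot H_1\cdots H_{N-2}\cdot Z$$
on $N^1(P)_\Rbb$ has at most one positive eigenvalue.
\end{theorem}

The proof occupies the rest of this section.

\subsection{}\label{numerics}
Fix very ample line bundles $H_1,\dots,H_{N-1}$. For $I\subset\{1,\dots,N-1\}$
put $H_I=\bigotimes_{i\in I}H_i$, and let $H=H_1\otimes\dots\otimes H_{N-1}$.
For a sheaf $F$ of dimension $\le N$ define the integers
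$$r(F)=H\cdot H_1\cdots H_{N-1}\cdot[F]_N\quad,\quad
d(F)=\sum_I(-1)^{|I|}\chi(F\otimes H_I^{-1})\quad.$$
Both are additive in exact sequences. Further:
\begin{itemize}
\item if $\dim F=N$, then $r(F)>0$;
\item if $\dim F<N$, then $r(F)=0$ and $d(F)=H_1\cdots H_{N-1}\cdot[F]_{N-1}
\ge0$, with equality exactly when $\dim F\le N-2$;
\item $d(F\otimes L)=d(F)+L\cdot H_1\cdots H_{N-1}\cdot[F]_N$ for every line
bundle $L$.
\end{itemize}
Given an integer $s$, we call a sheaf $F$ of dimension $N$ {\em
$s$-bounded\/} if $d(F')<s\,r(F')$ for all nonzero subsheaves $F'\subset F$.
By the second property, such a sheaf is pure.

\begin{prop}\label{langton}
Let $E$ be integral of dimension $N$, let $L$ be a line bundle on $P$, and
let $s$ be an integer with $d(\overline E\otimes L)<s\,r(\overline E)$. Then
there is an $s$-bounded sheaf with the same $N$-cycle and the same class in
the Grothendieck group of $\Coh(P)$ as $\overline E\otimes L$.
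\end{prop}

\begin{proof}
Put $\varphi(F)=d(F\otimes L)-s\,r(F)$. This function is additive, and
nonnegative on sheaves of dimension $<N$. It is bounded above on the
subsheaves of any given $F$. Indeed, by filtering $F$ we may assume that $F$
is a line bundle on an integral subscheme. Then $\dim F/F'<N$, and so
$\varphi(F')\le\varphi(F)$, for all $0\ne F'\subset F$.

Let $\nu(F)\ge0$ be the maximum of $\varphi$ on subsheaves of $F$. Since
$$\varphi(F'+F'')+\varphi(F'\cap F'')=\varphi(F')+\varphi(F'')\quad,$$
there is a largest subsheaf $B(F)$ attaining it. Every nonzero subsheaf of
$G(F)=F/B(F)$ has $\varphi<0$. If $\varphi(F)<0$, then $G(F)$ is therefore
nonzero and pure of dimension $N$.

Let $E'$ be a lattice, and $0\to B\to\overline{E'}\to G\to0$ an exact
sequence. The {\em elementary modification\/} $E''=\ker(E'\to G)$ is a
lattice. As $\hbar E'/\hbar E''\cong G$, there is an exact sequence
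$0\to G\to\overline{E''}\to B\to0$. Thus elementary modifications preserve
the class and the $N$-cycle of the special fiber.

Among the lattices reached from $E$ by finitely many elementary
modifications, choose $E^0$ with $\nu(\overline{E^0})$ minimal. Define
inductively
$$B^j=B(\overline{E^j})\quad,\quad G^j=G(\overline{E^j})\quad,\quad
E^{j+1}=\ker(E^j\to G^j)\quad.$$
Each $G^j$ is pure of dimension $N$, since $\varphi(\overline{E^j})=
\varphi(\overline E)<0$. The sequence $0\to G^j\to\overline{E^{j+1}}\to
B^j\to0$ gives
$$\varphi(B^{j+1})\le\varphi(B^{j+1}\cap G^j)+\varphi(B^j)\le\varphi(B^j)
\quad.$$
By minimality these are equalities for all $j$, so $B^{j+1}\cap G^j=0$. We
obtain injections $B^{j+1}\to B^j$ and $G^j\to G^{j+1}$, the second induced
by $\hbar$. They have the same cokernel $C^j$, and $\varphi(C^j)=0$.

The integers $r(B^j)\ge 0$ are nonincreasing, so $r(C^j)=0$ for $j\ge j_1$,
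say. Together with $\varphi(C^j)=0$ this gives $\dim C^j\le N-2$. Hence the
pure sheaves $G^j$, $j\ge j_1$, have the same reflexive hull, and form an
increasing chain of subsheaves of it (\cite{HL}, \S1.1). This chain
stabilizes, say for $j\ge j_2$.

Now $E^{j_2}\supset E^{j_2+1}\supset\cdots$ is a formal quotient whose fiber
has dimension $N$. As $E$ is integral, $B^{j_2}=0$. This says that
$\overline{E^{j_2}}\otimes L$ is $s$-bounded.
\end{proof}

Note that $L$ was applied only to special fibers. This is why it need not
extend to the deformation.

\subsection{}
Next we restrict to a generic surface and a generic curve. Let
$V_i=H^0(P,H_i)$, let $K$ be the function field of the affine space
$V=V_1\times\dots\times V_{N-1}$, and let $\sigma_i$ be the tautological
section of $H_i$ on $P\times V$. Define subschemes of $P_K$ by
$$S=\{\sigma_1=\dots=\sigma_{N-2}=0\}\quad,\quad
C=S\cap\{\sigma_{N-1}=0\}\quad,$$
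and denote by $F_S$, $F_C$ the pull-backs of a sheaf $F$ on $P$.

The common zero-scheme $\mathcal I\subset P\times V$ of all the $\sigma_i$ is
a vector bundle over $P$, and $C$ is the generic fiber of $\mathcal I\to V$.
Thus $C\to P$ is flat, and the associated points of $F_C$ are generic points
of fibers of $\mathcal I$ over associated points of $F$. The same applies to
each partial intersection. So if $F$ is pure of dimension $N$, then the
$\sigma_i$ form a regular sequence on $F_K$, and $F_S$, $F_C$ are pure of
dimensions $2$, $1$. In this case
$$\chi(F_C)=d(F)\quad,\quad \deg F_C=r(F)\quad,$$
where $\deg$ is the degree with respect to $H$ of the cycle of a
one-dimensional sheaf.

Write $Z=\sum m_iZ_i$, and let $W\subset P$ be defined by the ideal
$\prod\mathcal J_{Z_i}^{m_i}$. Every pure sheaf with cycle $Z$ is an
$\cO_W$-module, since this ideal kills its generic stalks. The scheme
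$W_C=W_K\cap C$ is a curve.

\begin{lemma}\label{gm}
Given $Z$ and $s$, there is an integer $c$ such that
$H^0(F_C\otimes H^{-c})=0$ for every $s$-bounded sheaf $F$ with cycle $Z$.
\end{lemma}

\begin{proof}
For $v,w\in V_i$, the expression $v\,\partial_w-w\,\partial_v$ is a vector
field on $P\times V$ along the fibers over $P$, with values in $H_i$. It
kills every $\sigma_j$, so it is tangent to $\mathcal I$. Multiplying these
fields by sections of $H\otimes H_i^{-1}$, we see that
$T_{\mathcal I/P}\otimes H$ is generated by global sections.

A sheaf pulled back from $P$ can be differentiated along the fibers of
$\mathcal I\to P$. So each global section of $T_{\mathcal I/P}\otimes H$
defines $\Cbb$-linear maps $F_C\otimes H^a\to F_C\otimes H^{a+1}$ satisfying
the Leibniz rule. Let $F^a\subset F_C$ be the image of the evaluation map
$$H^0(F_C\otimes H^a)\otimes_K H^{-a}\longrightarrow F_C\quad.$$
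Then $F^a\subset F^{a+1}$, and every local section of $T_{\mathcal I/P}$ maps
$F^a$ into $F^{a+1}$.

Let $r=r(F)$, which depends only on $Z$. Choose $b$ with $H^1(W_C,H^b)=0$,
and put $c=s+r+b$. Suppose that $F^{-c}\ne0$. For $a\ge-c$ the integers
$\deg F^a$ are nondecreasing and lie between $1$ and $r$. So there is an $a$
with $-c\le a<r-c$ and $\deg F^a=\deg F^{a+1}$. The stalks of $F^a$ at the
generic points of $W_C$ are then stable under $T_{\mathcal I/P}$.

We claim that these stalks come from $P$. Let $\eta$ be a generic point of
$W$, and let $u=(u_1,\dots,u_l)$ be fiber coordinates on $\mathcal I$ near
$\eta$. The stalk of $F_C$ at the generic point of $W_C$ over $\eta$ is a
localization of $F_\eta[u]$. The stalk of $F^a$ meets $F_\eta[u]$ in an
$\cO_\eta[u]$-submodule stable under all $\partial/\partial u_i$. By Taylor's
formula $p(0)=\sum_\alpha(-u)^\alpha\partial^\alpha p/\alpha!$, such a
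submodule contains all coefficients of its elements. Hence it equals
$F'_\eta[u]$ for a submodule $F'_\eta\subset F_\eta$.

Let $F'\subset F$ consist of the sections whose germ at each $\eta$ lies in
$F'_\eta$. Then $F/F'$ is zero or pure of dimension $N$. The map
$F^a\to(F/F')_C$ vanishes at generic points, hence vanishes. So
$F^a\subset F'_C$, with quotient of finite length, and
$$d(F')\ge\chi(F^a)\quad,\quad r(F')=\deg F^a>0\quad.$$
On the other hand, $F^a\otimes H^a$ is a quotient of a sum of copies of
$\cO_{W_C}$. Therefore $H^1(F^a\otimes H^{a+b})=0$, and
$\chi(F^a)+(a+b)\deg F^a\ge0$. As $-(a+b)>s$, we get $d(F')>s\,r(F')$. This
is a contradiction.
\end{proof}

\begin{lemma}\label{bound}
Given $Z$, $s$ and $d_0$, the numbers $\chi(F_S)$ are bounded above as $F$
ranges over the $s$-bounded sheaves with cycle $Z$ and $d(F)=d_0$.
\end{lemma}

\begin{proof}
Put $A=H_{N-1}$. With $c$ as in Lemma~\ref{gm}, choose $c'$ so that
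$A^{c'}\otimes H^{-c}$ is globally generated. Multiplying by a general
section of it shows that $H^0(F_C\otimes A^{-c'})=0$.

Two general sections of $A$ define a finite map $W_C\to\Pbb^1_K$. The direct
image of $F_C$ is a vector bundle $\bigoplus_{i=1}^e\cO(a_i)$, whose rank $e$
depends only on $Z$. We have $a_i<c'$ for all $i$, and $\sum(a_i+1)=d_0$. So
the $a_i$ lie in a finite set independent of $F$.

Now consider the exact sequences
$$0\to F_S\otimes A^{j-1}\to F_S\otimes A^j\to F_C\otimes A^j\to0\quad.$$
We have $H^0(F_S\otimes A^j)=0$ for $j\ll0$ by purity, and
$H^2(F_S\otimes A^j)=0$ for $j\gg0$. Hence
\begin{align*}
\chi(F_S)\le h^0(F_S)+h^2(F_S)
&\le\sum_{j\le0}h^0(F_C\otimes A^j)+\sum_{j\ge1}h^1(F_C\otimes A^j)\\
&=\sum_{i=1}^e\frac{(a_i+1)(a_i+2)}2\quad,
\end{align*}
and this is bounded.
\end{proof}

\subsection{}
We can now conclude.

\begin{proof}[Proof of Theorem~\ref{index}]
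Having at most one positive eigenvalue is a closed condition. By continuity
and scaling we may assume that $H_1,\dots,H_{N-2}$ are very ample line
bundles. Choose a further very ample $H_{N-1}$. It suffices to show that the
form is negative semidefinite on the hyperplane orthogonal to $H_{N-1}$. This
hyperplane is rational, so it is enough to consider line bundles $L$ with
$$L\cdot H_1\cdots H_{N-1}\cdot Z=0\quad.$$

For such an $L$, the number $d(\overline E\otimes L^m)=d(\overline E)$ is
independent of $m$. Fix an integer $s>d(\overline E)/r(\overline E)$. For
each $m$, Proposition~\ref{langton} gives an $s$-bounded sheaf $F_m$ with
cycle $Z$ and with the class of $\overline E\otimes L^m$. By
Lemma~\ref{bound}, $\chi((F_m)_S)$ is bounded above. But
\begin{align*}
\chi((F_m)_S)&=\sum_{I\subset\{1,\dots,N-2\}}(-1)^{|I|}
\chi(\overline E\otimes L^m\otimes H_I^{-1})\\
&=\frac{m^2}2\,L^2\cdot H_1\cdots H_{N-2}\cdot Z+O(m)
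\end{align*}
by Riemann-Roch. So $L^2\cdot H_1\cdots H_{N-2}\cdot Z\le0$.
\end{proof}

\begin{corol}\label{af}
Let $Z$ be as in Theorem~\ref{index}, let $\alpha,\beta$ be nef classes, and
let $\gamma$ be a product of $N-2$ nef classes. Then
$$(\alpha\cdot\beta\cdot\gamma\cdot Z)^2\ge
(\alpha^2\cdot\gamma\cdot Z)\,(\beta^2\cdot\gamma\cdot Z)\quad,$$
and the sequence $\alpha^i\cdot\beta^{N-i}\cdot Z$ is log-concave. For nef
$\alpha_1,\dots,\alpha_k$, the polynomial $(\sum x_i\alpha_i)^N\cdot Z$ is
Lorentzian in the sense of \cite{BH}.
\end{corol}

\begin{proof}
For ample classes all intersection numbers are positive, and the assertions
follow directly from Theorem~\ref{index} (for the last, see \cite{BH},
Theorem~2.25). All three conditions are preserved in the limit.
\end{proof}


\section{The characteristic cycle of a simple module}\label{cycles}

\subsection{}
From now on $X$ is a nonsingular irreducible projective variety of dimension
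$n$. It is useful to allow algebras slightly more general than $\cD_X$. Let
$\Lambda=\bigcup_{k\ge0}\Lambda_k$ be a sheaf of filtered $\Cbb$-algebras on
$X$ with $\Lambda_0=\cO_X$ and $\gr\Lambda=\Sym\cT$, where $\cT$ is locally
free of finite rank. For $\Lambda=\cD_X$, or a sheaf of twisted differential
operators, $\cT$ is the tangent sheaf.

A coherent $\Lambda$-module $M\ne0$ is generated by an $\cO$-coherent
subsheaf $M_0$, and $M_k=\Lambda_kM_0$ is a good filtration. We view $\gr M$
as a sheaf on $\Spec\Sym\cT$, and let $N$ be its dimension. The {\em
characteristic cycle\/} $\Ch(M)=[\gr M]_N$ does not depend on the good
filtration, and $N$-dimensional characteristic cycles are additive in exact
sequences (cf.~\cite{HTT}, \S2.2 and Appendix~D). Let $\bCh(M)$ be the
closure of $\Ch(M)$ in
$$\pi:\ P=\Proj\big((\Sym\cT)[t]\big)\longrightarrow X\quad,$$
and let $\xi=c_1(\cO_P(1))$. Thus $\bCh(M)$ is the $N$-cycle of the sheaf
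defined by the graded module $(\gr M)[t]$.

\begin{defin}
A coherent module $M\ne0$ is {\em critical\/} if $\Ch(M')=\Ch(M)$ for every
nonzero coherent submodule $M'$.
\end{defin}

Simple modules are of course critical.

\begin{theorem}\label{main}
Let $M$ be a critical $\Lambda$-module with $N\ge2$; for example, a simple
coherent $\cD_X$-module with $n\ge2$. Then for all nef classes
$H_1,\dots,H_{N-2}$ on $P$, the form
$$(\alpha,\beta)\mapsto\alpha\cdot\beta\cdot H_1\cdots H_{N-2}\cdot\bCh(M)$$
on $N^1(P)_\Rbb$ has at most one positive eigenvalue. The conclusions of
Corollary~\ref{af} hold for $Z=\bCh(M)$.
\end{theorem}

By the Riemann-Hilbert correspondence, this applies to every simple perverse
sheaf with complex coefficients.

\subsection{}
To prove the theorem we exhibit $(\gr M)[t]$ as the special fiber of an
integral object. We use a Rees construction in two central variables:
$$\cA=\bigoplus_{i,k\ge0}\Lambda_{\min(i,k)}\,\hbar^it^k\quad,\quad
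E=\bigoplus_{i,k\ge0}M_{\min(i,k)}\,\hbar^it^k\quad.$$
These are graded by the exponent of $t$, and their graded pieces are coherent
over $\cO_X[\hbar]$. The algebra $\cA$ is generated over $\cO_X[\hbar]$ by
$t$ and $\hbar t\Lambda_1$. It is locally noetherian, since filtering by the
order of operators gives a finitely generated commutative $\cO_X$-algebra.
The $\cA$-module $E$ is generated by $M_0$ and has no $\hbar$-torsion, and
$$\cA/\hbar\cA=(\Sym\cT)[t]\quad,\quad E/\hbar E=(\gr M)[t]\quad.$$

Call a coherent graded $\cA$-module {\em irrelevant\/} if it vanishes in
large degrees. Let $\cC$ be the quotient of the category of coherent graded
$\cA$-modules by the irrelevant ones. By Serre's description of $\Coh(P)$,
the category $\cC$ is a deformation of $P$. The object $E$ is flat, and
$[\overline E]_N=\bCh(M)$. So Theorem~\ref{main} follows from
Theorem~\ref{index} and the next result.

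\begin{prop}\label{integral}
If $M$ is critical, then $E$ is an integral object of $\cC$.
\end{prop}

\begin{proof}
Consider a formal quotient of a lattice in $E$, with fiber $G$. We will turn
it into a submodule of $M$ defined over a larger field.

Represent the lattice by a graded submodule $E^0\subset E$ containing
$\hbar^aE$. Represent the $j$-th term of the chain by the largest possible
graded submodule $E^j\subset E^0$, so that $E^0/E^j$ has no nonzero
irrelevant submodule. Then $\hbar E^j\subset E^{j+1}\subset E^j$. The modules
$E^j/E^{j+1}$ have no nonzero irrelevant submodule, and they all define the
sheaf $G$. So multiplication by $\hbar$ gives injections
$$E^0/E^1\hookrightarrow E^1/E^2\hookrightarrow\cdots\hookrightarrow
\bigoplus_k\pi_*G(k)\quad.$$
The first and last modules agree in degrees $k\ge k_0$, for some $k_0$. Hence
all these maps are bijective in those degrees.

Fix $k\ge k_0$ and put $Q^j_k=E^0_k/E^j_k$. By what we just saw,
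$Q^j_k=Q^{j+1}_k/\hbar^jQ^{j+1}_k$, and $Q^j_k$ is flat over
$\Cbb[\hbar]/(\hbar^j)$. Let $R=\Cbb[[\hbar]]$. By Grothendieck's existence
theorem (\cite{EGA}, \S5), the $Q^j_k$ are the reductions of an $R$-flat
coherent sheaf $Q_k$ on $X_R$, which fits in an exact sequence
$$0\longrightarrow J_k\longrightarrow E^0_k\otimes_{\Cbb[\hbar]}R
\longrightarrow Q_k\longrightarrow0\quad.$$
The sheaf $J_k$ is $R$-flat. Its special fiber is the degree $k$ part $B_k$
of $B=E^1/\hbar E^0$.

Multiplication by $t$ induces an $\cO$-linear map $J_k\to Q_{k+1}$. It
vanishes modulo every power of $\hbar$, because the $E^j$ are submodules. As
$X_R$ is proper over $R$, it vanishes; that is, $tJ_k\subset J_{k+1}$. It
follows that multiplication by $\hbar t\Lambda_1$ induces an $\cO$-linear map
$\cT\otimes J_k\to Q_{k+1}$, and this vanishes for the same reason. Now
invert $\hbar$, and write $K=\Cbb((\hbar))$. We obtain coherent subsheaves
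$$J_{k,K}\subset M_k\otimes K\quad\text{with}\quad
\Lambda_1J_{k,K}\subset J_{k+1,K}\quad.$$

Assume that $B$ defines a nonzero sheaf $\widetilde B$ on $P$. We must show
that $\dim G<N$. Choose $k_1\ge k_0$ with $B_{k_1}\ne0$. The sheaves
$M'_k=\Lambda_{k-k_1}J_{k_1,K}\subset J_{k,K}$ form a good filtration of a
nonzero submodule $M'$ of $M\otimes K$. Let $A$ be a line bundle on $X$ such
that $\xi+A$ is ample on $P$. We claim that
\begin{equation}\label{growth}
h^0(X_K,M'_k\otimes A^k)=\big((\xi+A)^N\cdot\bCh(M)\big)\frac{k^N}{N!}
+O(k^{N-1})\quad.
\end{equation}
For a good filtration of a nonzero submodule of $M$ itself, this follows from
Serre vanishing on $P$ and the assumption that $M$ is critical. We reduce to
that case. The data $X,\Lambda,M,M_0,A$ are defined over a countable subfield
$\kappa\subset\Cbb$, and $J_{k_1,K}$ is defined over a countable extension
$\kappa'\subset K$ of $\kappa$. Base change along a $\kappa$-embedding
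$\kappa'\to\Cbb$ replaces $M'$ by a nonzero submodule of $M$, and does not
change the left side of \eqref{growth}. This proves the claim.

By semicontinuity,
$$h^0(X_K,M'_k\otimes A^k)\le h^0(X_K,J_{k,K}\otimes A^k)
\le h^0(X,B_k\otimes A^k)\quad.$$
Comparing with \eqref{growth} gives $(\xi+A)^N\cdot[\widetilde B]_N\ge
(\xi+A)^N\cdot\bCh(M)$. Now $E^0$ is reached from $E$ by the elementary
modifications $E^0+\hbar^iE$, $i=1,\dots,a$. Therefore
$$[\widetilde B]_N+[G]_N=[\overline{E^0}]_N=\bCh(M)\quad,$$
and it follows that $[G]_N=0$.
\end{proof}

\subsection{}\label{twist}
The freedom in the choice of $\Lambda$ lets us complete the cotangent bundle
in other ways, and this makes more classes nef. Let $A$ be a globally
generated line bundle on $X$, and put
$$P_A=\Proj\big(\Sym(TX\otimes A^{-1})[t]\big)\quad.$$
Its divisor at infinity $\{t=0\}$ is again $\Pbb(T^*X)$, and $\cO_{P_A}(1)$
restricts to $\xi-A$ there. For a coherent $\cD_X$-module $M$, let
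$\bCh_A(M)$ be the $N$-cycle on $P_A$ defined by
$\big(\bigoplus_k\gr_kM\otimes A^{-k}\big)[t]$.

\begin{corol}\label{twisted}
If $M$ is a simple coherent $\cD_X$-module and $n\ge 2$, then the conclusions
of Theorem~\ref{main} hold for the cycle $\bCh_A(M)$ on $P_A$.
\end{corol}

\begin{proof}
Let $D\in|A|$ be general, with local equation $z$. Then $z$ is a
non-zero-divisor on $\gr M$, hence on $M$. Writing $\cD_j$ for the operators
of order $\le j$, set
$$\Lambda_k=\sum_{j\le k}z^j\cD_j\quad,\quad M'_k=\sum_{j\le k}z^jM_j\quad.$$
Then $\Lambda$ is the algebra generated by $\cO_X$ and $TX(-D)$, and
$M'=\bigcup M'_k$ is a filtered $\Lambda$-module. Since $z^kM_k\cap
M_{k-1}=z^kM_{k-1}$, we have $\gr_kM'=\gr_kM\otimes A^{-k}$. Similarly
$\gr\Lambda=\Sym(TX\otimes A^{-1})$. So $\bCh(M')=\bCh_A(M)$, and it suffices
to show that $M'$ is critical.

A nonzero submodule of $M'$ restricts to a nonzero submodule of
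$M|_{X\smallsetminus D}$, which is simple. So it agrees with $M'$ away from
$D$. No component of $\Ch(M')$ lies over $D$, and hence the submodule has the
same characteristic cycle as $M'$.
\end{proof}


\section{Inequalities for shadows}\label{shadows}

\subsection{}
In this section $n\ge2$ and $M$ is a holonomic $\cD_X$-module, possibly with
irregular singularities. Write $\Ch(M)=\sum_Wm_W[T^*_WX]$. The {\em rank\/}
of $M$ is $m_X$. By Kashiwara's index theorem (\cite{HTT}, \S4.6), the
constructible function
$$\varphi_M=\sum_W(-1)^{\dim W}m_W\Eu_W$$
is the stalkwise Euler characteristic of the perverse sheaf $\DR(M)$.

Define Segre classes
$$\check s_j(M)=\pi_*\big(\xi^{n-j}\cap\bCh(M)\big)\in A_jX\quad.$$
The {\em shadow\/} of the characteristic cycle is
$c(T^*X)\cap\sum_j\check s_j(M)$. It equals MacPherson's class
$c_*(\varphi_M)$ with the sign of the odd-dimensional components reversed
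(\cite{Alu04}, \S4; for the zero section this is immediate). If $\DR(M)$ is
the intersection complex of a rational homology manifold $W$, then
$c_*(\varphi_M)$ is the Chern-Schwartz-MacPherson class of $W$, up to sign.

Our first inequality needs no positivity assumption on $X$.

\begin{theorem}\label{bogomolov}
Let $M$ be simple of rank $r>0$, and let $\Delta=\sum m_D[D]$, the sum being
over prime divisors. Then for all nef classes $H_1,\dots,H_{n-2}$ on $X$,
$$\big(\Delta^2-r\,\check s_{n-2}(M)\big)\cdot H_1\cdots H_{n-2}\ge0\quad.$$
\end{theorem}

\begin{proof}
We may assume that the $H_i$ are ample. Let $q$ be the form of
Theorem~\ref{main} for their pull-backs, and let $H$ be an ample class on
$X$. Since $\check s_n(M)=r[X]$ and $\check s_{n-1}(M)=\Delta$, we have
$q(H,H)>0$ and $q(r\xi-\Delta,H)=0$. Hence
$$0\ge q(r\xi-\Delta,r\xi-\Delta)
=r\,\big(r\,\check s_{n-2}(M)-\Delta^2\big)\cdot H_1\cdots H_{n-2}\quad.
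\qedhere$$
\end{proof}

\begin{example}
Let $D$ be an irreducible curve on a surface $X$, whose singularities are
$\nu$ nodes and $\kappa$ ordinary cusps. Consider an irreducible local system
of rank $r$ on $X\smallsetminus D$ whose monodromy $T$ around $D$ has
$\operatorname{rk}(T-1)=1$. For its intermediate extension, $\Delta=D$. The
conormal variety of $D$ contributes $D^2-2\nu-3\kappa$ to $\deg\check s_0$,
and points contribute nonnegatively. So
$$r\,(D^2-2\nu-3\kappa)\le D^2\quad.$$
This is a linear analogue of the index bounds of Nori \cite{Nor}. For
Zariski's sextic with six cusps on a conic it gives $r\le2$, which is
attained by the two-dimensional representation of $S_3$.
\end{example}

\begin{prop}\label{nef}
Assume that $TX$ is nef; for example, let $X$ be a flag manifold or an
abelian variety. If $M$ is simple and $H$ is nef, then the sequence
$H^j\cdot\check s_j(M)$ is log-concave.
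\end{prop}

\begin{proof}
The class $\xi$ is nef, so Theorem~\ref{main} applies to $\xi$ and $H$.
\end{proof}

\subsection{}
On $X=\Pbb^n$ more is true. Let $h$ be the hyperplane class and take
$A=\cO(1)$ in \S\ref{twist}. As $T\Pbb^n(-1)$ is globally generated, the
class $\eta=c_1(\cO_{P_A}(1))$ is nef. On $\Pbb(T^*\Pbb^n)$ it restricts to
$\xi-h$, the hyperplane class of the dual projective space. We call
$$\delta_j=\eta^{n-j}\cdot h^j\cdot\bCh_A(M)\quad,\quad 0\le j\le n\quad,$$
the {\em polar degrees\/} of $M$. Thus $\delta_n$ is the rank, and the other
$\delta_j$ are the bidegrees of the projectivized characteristic cycle.

Expanding $1/(1-\xi)$ in powers of $\xi-h$ shows that the shadow of $\Ch(M)$
is $\sum_j\delta_j\,h^{n-j}(1-h)^{j+1}$. Equivalently, as in Piene's formula
for Chern-Mather classes \cite{Pie},
\begin{equation}\label{piene}
c_*(\varphi_M)=\sum_j(-1)^j\delta_j\;c(T\Pbb^j)\cap[\Pbb^j]\quad.
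\end{equation}
Let $\chi_k$ be the Euler characteristic of $\DR(M)$ on a general linear
subspace of codimension $k$. Restricting to a general hyperplane multiplies
$c_*$ by $h/(1+h)$ (\cite{Alu13}), so $\chi_k=\sum_{j\ge k}(-1)^j(j-k+1)
\delta_j$. That is,
\begin{equation}\label{euler}
\delta_j=(-1)^j(\chi_j-2\chi_{j+1}+\chi_{j+2})\quad.
\end{equation}

\begin{theorem}\label{polar}
The polar degrees of a simple holonomic module on $\Pbb^n$ form a log-concave
sequence. If the rank $r=\delta_n$ is positive and $e=\delta_{n-1}$, then
$$\delta_{n-k}\le e\left(\frac er-1\right)^{k-1}\quad\text{for }1\le k\le n
\quad.$$
\end{theorem}

\begin{proof}
The first assertion is Corollary~\ref{twisted} for $\eta$ and $h$. For the
second, note that $\deg\Delta=e$ and $\deg\check s_{n-2}=\delta_{n-2}+e$. So
Theorem~\ref{bogomolov} gives $\delta_{n-2}\le e\,(e/r-1)$. By log-concavity
the ratios $\delta_{j-1}/\delta_j$ do not increase as $j$ decreases, and once
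a term vanishes so do all terms of lower index.
\end{proof}

The bounds are attained, for all $k$ at once, by the intermediate extension
of a nontrivial rank one local system on the complement of a nonsingular
hypersurface of degree $e$. Simplicity cannot be dropped: the sum of
$\cO_{\Pbb^2}$ and the simple module supported at a point has polar degrees
$1,0,1$.

By Huh's characterization of bidegrees (\cite{Huh}, Theorem~21), the first
assertion says that the coefficients $\delta_j$ in \eqref{piene} are
proportional to the bidegrees of an {\em irreducible\/} subvariety of
$\Pbb^n\times\Pbb^n$.

\subsection{}
Polar degrees control Betti numbers, by the following form of the Lefschetz
pencil argument. For a complex $\mathcal F$ on $\Pbb^n$ and a subvariety $U$,
write $b(U,\mathcal F)=\sum_i\dim H^i(U,\mathcal F)$.

\begin{lemma}\label{pencil}
Let $\mathcal F$ be a perverse sheaf on $\Pbb^n$, with numbers $\delta_j$
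defined by \eqref{euler}. Then $b(\Pbb^n,\mathcal F)\le\sum_j(j+1)\delta_j$.
\end{lemma}

\begin{proof}
Let $L,L'$ be general hyperplanes, and let $u,u'$ be the inclusions of their
complements. By transversality,
$$Ru_*u^*u'_!u'^*\mathcal F\cong u'_!u'^*Ru_*u^*\mathcal F\quad.$$
Artin vanishing on the two affine complements shows that the cohomology of
this perverse sheaf lies in degree $0$ (this is Beilinson's argument,
\cite{Bei}, Lemma~3.3). Its dimension is then $\chi_0-2\chi_1+\chi_2=
\delta_0$. The long exact sequence of the pair, and the Gysin sequence for
$L$, give
\begin{align*}
b(\Pbb^n\smallsetminus L,\mathcal F)&\le\delta_0+
b(L'\smallsetminus L,\mathcal F)\quad,\\
b(\Pbb^n,\mathcal F)&\le b(\Pbb^n\smallsetminus L,\mathcal F)+b(L,\mathcal F)
\quad.
\end{align*}
The restriction of $\mathcal F[-1]$ to a general hyperplane is perverse, with
numbers $\delta_1,\dots,\delta_n$. By induction, the first inequality gives
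$b(\Pbb^n\smallsetminus L,\mathcal F)\le\sum\delta_j$, and then the second
gives the statement.
\end{proof}

Combining this with Theorem~\ref{polar}:

\begin{corol}\label{betti}
Let $M$ be a simple holonomic module of rank $r>0$ on $\Pbb^n$, and let
$e=\sum_Dm_D\deg D$, the sum being over prime divisors. Then
$$b(\Pbb^n,\DR(M))\le(n+1)\,r+e\sum_{k=1}^n(n-k+1)
\left(\frac er-1\right)^{k-1}\quad.$$
\end{corol}

These modules are the intermediate extensions of irreducible connections on
open subsets of $\Pbb^n$. The number $e$, which includes the irregularity,
can be read on a general line. The bound does not depend on the behavior of
the connection in codimension~$2$ or more.

\begin{corol}\label{castelnuovo}
Let $W\subset\Pbb^n$ be an irreducible nondegenerate variety of dimension
$w\ge1$, codimension $a\ge1$ and degree $d$, with arbitrary singularities.
Let $g$ be the geometric genus of a general curve section. Then
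$$\sum_i\dim IH^i(W)\le d\sum_{k=0}^w(w-k+1)\lambda^k\quad,$$
where
$$\lambda=\frac{2g-2+2d}d\le\frac{(d-1+a/2)^2}{ad}\quad.$$
For fixed $w$ and $a$ the sum is thus at most $d^{w+1}/a^w+O(d^w)$, and the
leading term is optimal.
\end{corol}

\begin{proof}
The intersection complex of $W$ is simple, and restricts on a general linear
section to the intersection complex of that section, up to shift. By
\eqref{euler} its polar degrees satisfy $\delta_j=0$ for $j>w$, $\delta_w=d$,
and $\delta_{w-1}=2g-2+2d$. Theorem~\ref{polar} gives $\delta_{w-k}\le
d\lambda^k$, and Lemma~\ref{pencil} applies.

Write $d-1=ma+\epsilon$ with $0\le\epsilon<a$. Castelnuovo's bound for curves
in $\Pbb^{a+1}$ reads
$$2g\le\frac{(d-1-\epsilon)(d-1+\epsilon-a)}a\le\frac{(d-1-a/2)^2}a\quad,$$
which gives the estimate for $\lambda$.

For optimality, let $Y\subset\Pbb^n$ be a variety of dimension $w+1$ and
minimal degree $a$. Let $W$ be its section by a general hypersurface of
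degree $k\ge2$, so $d=ka$. The Euler characteristic of $IH^*(W)$ is, up to
sign, the degree of $\frac{kh}{1+kh}\cap c_*(\varphi)$, where $\varphi$ is
the function of the intersection complex of $Y$. This is a polynomial in $k$
with leading term $\pm ak^{w+1}=\pm d^{w+1}/a^w$.
\end{proof}

For nonsingular $W$, a bound with this leading term is due to Zak \cite{Zak}.

\subsection{}
Finally, let $M$ be a holonomic module over the Weyl algebra
$\Cbb\langle x_1,\dots,x_n,\partial_1,\dots,\partial_n\rangle$, generated by
an element $m\ne0$. For $k,l\gg0$ the dimension of the span of
$$\{x^\beta\partial^\alpha m:\ |\beta|\le l,\ |\alpha|\le k\}$$
is a polynomial $p(l,k)$ (\cite{DL}, \S5). Its degree is $n$, by comparison
with the Bernstein filtration. Write its leading form as
$$\sum_{i=0}^n\rho_i\,\frac{l^{n-i}k^i}{(n-i)!\,i!}\quad.$$
Then $\rho_0$ is the rank of $M$ over $\Cbb[x]$. By symmetry $\rho_n$ is its
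rank over $\Cbb[\partial]$, that is, the rank of its Fourier transform.

\begin{corol}\label{fourier}
If $M$ is simple, then $\rho_0,\dots,\rho_n$ is log-concave. In particular
$\rho_i^{\,n}\ge\rho_0^{\,n-i}\rho_n^{\,i}$ for all $i$.
\end{corol}

\begin{proof}
Let $u:\Abb^n\to\Pbb^n$ be the inclusion, with hyperplane at infinity $L$.
The $\partial_i$ extend to vector fields on $\Pbb^n$ vanishing along $L$. Let
$\Lambda$ be the algebra they generate over $\cO_{\Pbb^n}$. Then $\cT$ is
trivial of rank $n$, and $P=\Pbb^n\times\Pbb^n$ with hyperplane classes $h$
and $\xi$.

Let $M'=\Lambda m\subset u_*M$. For fixed $k$ and $l\gg0$, the span above is
$H^0(\Pbb^n,(\Lambda_km)(lL))$. Hence $p$ is the Hilbert polynomial of
$(\gr M')[t]$ on $P$, and $\rho_i=h^{n-i}\cdot\xi^i\cdot\bCh(M')$.

A nonzero coherent submodule of $M'$ agrees with $M'$ on $\Abb^n$, as $M$ is
simple. So it contains the submodule $M'(-aL)$ for some $a$, and the latter
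has the same characteristic cycle as $M'$. Thus $M'$ is critical, and
Theorem~\ref{main} applies.
\end{proof}

\subsection{}
Two questions are left open. The first concerns positive characteristic. The
proof of Theorem~\ref{index} uses characteristic~$0$ only in Taylor's
formula, in Lemma~\ref{gm}. We do not know whether the theorem holds over
every field, nor whether its conclusion holds for Saito's characteristic
cycle \cite{Sai} of a simple $\ell$-adic perverse sheaf.

The second leads back to \cite{Alu04}. We have shown that the characteristic
cycle of a simple module satisfies the Hodge index theorem as if it were the
Proj of a graded domain, but we have not produced such a domain. Is the
polynomial $(\sum x_i\alpha_i)^N\cdot\bCh(M)$ always a limit of multiples of
volume polynomials of nef classes on irreducible varieties? For two classes
this follows from Theorem~\ref{main} and \cite{Huh}. A positive answer in
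general would transfer to characteristic cycles all homogeneous inequalities
known for irreducible varieties.


\end{document}
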